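# The Green–Lazarsfeld index of a Segre–Veronese variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X=\mathbb P^{n_1}\times\cdots\times\mathbb P^{n_t}$ be a product of projective spaces over a field of characteristic zero, embedded by $L=\mathcal O(d_1,\dots,d_t)$. The Green–Lazarsfeld index of $(X,L)$ is the largest $p$ for which $L$ satisfies property $N_p$. We determine this index for all $n_s$ and $d_s$. If every $d_s$ is at least three, then it is the smallest of the numbers $3d_s-3$, for $n_s\ge 2$, and $2d_r+2d_s-3$, for $r\ne s$.

The formula follows from a vanishing theorem for the second cohomology of the tensor powers of the syzygy bundle of $L$. The alternating part of this theorem, for a single factor, is the conjecture of Ottaviani and Paoletti.

As a consequence, a line bundle on a flag variety satisfies $N_{3d-3}$ if it has degree at least $d$ on every Schubert curve.

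*2020 Mathematics Subject Classification.* 13D02, 14M25, 14F17.

*Key words and phrases.* Green–Lazarsfeld index, Koszul cohomology, Schur functor, Segre–Veronese variety, Syzygy bundle.

## Introduction.

Let $C$ be a rational normal curve. The ideal of $C$ is generated by quadrics and is resolved by an Eagon–Northcott complex, so all of its syzygies are linear. The same is true for the Veronese surface and for the scrolls $(\mathbb P^m\times\mathbb P^1,\mathcal O(1,d))$.

Other products of projective spaces have non-linear syzygies, and the problem is to locate the first one. Let $X=\mathbb P^{n_1}\times\cdots\times\mathbb P^{n_t}$ and $L=\mathcal O(d_1,\dots,d_t)$, with all $n_s$ and $d_s$ positive. Write
$$K_{p,q}(X,L)=\operatorname{Tor}_p^{\operatorname{Sym}H^0(L)}\Big(\bigoplus_m H^0(L^m),\mathbb C\Big)_{p+q}.$$
The bundle $L$ satisfies $N_p$ if $K_{i,q}(X,L)=0$ for all $i\le p$ and $q\ge2$. The index of $(X,L)$ is the supremum of such $p$. It is the same over all fields of characteristic zero, so we work over $\mathbb C$.

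Let $\gamma(X,L)$ be the smallest number in the following list, or $\infty$ if the list is empty:

1. $3d_s$, whenever $n_s\ge2$ and $d_s\ge3$;
2. $2d_r+2d_s$, whenever $r\neq s$ and $d_r,d_s\ge2$;
3. $2d_s+4$, whenever two factors other than the $s$-th have degree one;
4. $8$, if $d_s=2$ for some $s$, and either $n_s\ge3$, or $n_s=2$ and some factor has degree one;
5. $6$, if two factors of degree one have dimension at least two.

We prove that
$$\operatorname{index}(X,L)=\gamma(X,L)-3.\tag{0.1}$$

For one factor, Green [G] proved that the index is at least $d$. Bruns, Conca, and Römer [BCR1] improved this to $d+1$. The case $d=2$ is contained in [JPW]. Ottaviani and Paoletti [OP] showed that the index is at most $3d-3$ when $n\ge2$ and $d\ge3$, and they conjectured equality. Their conjecture is known for the plane [Bi, OP]. Vu proved it for $d=3$ and, recently, for $d=4$; see [V].

For several factors, the index is known for Segre embeddings, by Lascoux [L] and Rubei [Ru1], and for $\mathbb P^1\times\mathbb P^1$, by Gallego and Purnaprajna [GP]. The general lower bound $\min d_s$ is due to Hering, Schenck, and Smith [HSS]. It was raised to $\min d_s+1$ in [BCR2].

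The syzygies of $L$ are computed by the exterior powers of $M_L=\ker(H^0(L)\otimes\mathcal O\to L)$. On a product, these exterior powers involve arbitrary Schur functors of the syzygy bundles of the factors. For this reason we need more than the Ottaviani–Paoletti conjecture. We prove that
$$H^2(\mathbb P^n,M_{\mathcal O(d)}^{\otimes N})=0\quad\text{for } N<3d,\tag{0.2}$$
and then we prove the corresponding statement for products. The duality argument which handles exterior powers on the plane does not apply to tensor powers, so (0.2) requires a proof even for $n=2$.

Our induction lowers $d$ by means of a variable hyperplane. Families of hyperplanes were used by Park [P] in his proof of asymptotic vanishing. The error terms in our induction disappear when certain partitions have a long first row. We estimate that row by removing first columns, one at a time. This step is related to the exact sequences for packing complexes in [Ra], and the resulting count resembles the greedy bound for transversals of a hypergraph. The determinantal cycles of Lemma 1.5 come from [BCR1]. Testing a Schur functor on a space of small dimension is the method of [Ru2], and Vu [V] combines it with determinantal cycles.

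Section 1 introduces the complexes and the operation of removing a column. Section 2 contains the estimate for the first row, which is the most delicate part of the argument. The induction step is set up in section 3. We prove (0.2) in section 4 and extend it to products in section 5. In section 6 we deduce (0.1) and give the application to Koszul algebras and flag varieties.

## 1. The complexes $C(\mathbf e;b)$.

**Data 1.1.** Let $V_1,\dots,V_t$ be complex vector spaces, with $\dim V_s=n_s+1$. Let $R$ be the $\mathbb Z^t$-graded ring $\bigotimes_s\operatorname{Sym}V_s$, and let $X=\prod_s\mathbb P(V_s)$. For $e\in\mathbb N^t$, we have $R_e=H^0(X,\mathcal O(e))$, and we put
$$M_e=\ker(R_e\otimes\mathcal O\to\mathcal O(e)).$$
The standard basis of $\mathbb Z^t$ is $\epsilon_1,\dots,\epsilon_t$, and $\mathbf 1=\sum\epsilon_s$. Vectors are compared componentwise. The number of rows of a partition $\lambda$ is $\ell(\lambda)$. We refer to [W] for Schur functors and Bott's theorem.

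**Definition 1.2.** Let $\mathbf e=(e_1,\dots,e_N)$ be a tuple of elements of $\mathbb N^t$, and let $b\in\mathbb Z^t$. For $I\subseteq\{1,\dots,N\}$, let $\mathbf e_I$ be the corresponding subtuple and $\Sigma_I$ the sum of its entries. Define $C(\mathbf e;b)$ to be the degree $b$ strand of the tensor product, over $R$, of the complexes $R_{e_i}\otimes R\to R(e_i)$, each placed in positions $0$ and $1$. Thus
$$C^q(\mathbf e;b)=\bigoplus_{|I|=q}R_{b+\Sigma_I}\otimes\bigotimes_{i\notin I}R_{e_i}.$$
Its cohomology is denoted $H^q(\mathbf e;b)$.

**Observation 1.3.**

**(a)** *If $b_s\ge-n_s$ for all $s$, then $H^q(\mathbf e;b)=H^q(X,M_{e_1}\otimes\cdots\otimes M_{e_N}(b))$.*

**(b)** *If $q\ge1$ and $H^q(\mathbf e;b)\ne0$, then $H^{q-1}(e_1,\dots,e_{i-1};b+e_i)\neq0$ for some $i$.*

**(c)** *If $b_s\ge\max(N-1,0)$ for all $s$, then $H^q(\mathbf e;b)=0$ for all $q\ge1$.*

*Proof.* In (a), $C(\mathbf e;b)$ is the complex of global sections of a right resolution of the bundle by acyclic sheaves. For (b), filter by the largest element of $I$.

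If $t=1$, then each $M_e$ is $1$-regular, so the tensor product is $N$-regular. This gives (c). In general, write $X=\mathbb P(V_1)\times Y$ and $e=(d,e')$. Then (c) follows by induction on $t$ from the Künneth formula and the exact sequence
$$0\to\operatorname{Sym}_dV_1\otimes M_{e'}\to M_e\to M_d\boxtimes\mathcal O_Y(e')\to0.\qquad\square\tag{1.4}$$

The complex $C(\mathbf e;b)$ is a complex of polynomial functors of each $V_s$. We say that $\lambda$ *occurs* in $H^q(\mathbf e;b)$, with respect to $V_s$, if $S_\lambda V_s$ is a non-zero summand. In that case $\lambda$ still occurs when $V_s$ is replaced by any space of dimension at least $\ell(\lambda)$. Taking $\dim V_s=1$ has the effect of deleting the $s$-th factor, provided $b_s\ge0$.

**Lemma 1.5.** *Suppose that $\lambda$ occurs in $H^q(\mathbf e;b)$ with respect to $V=V_s$. Put $\ell=\ell(\lambda)$, and assume that $H^q(\mathbf e_I;b)=0$ whenever $|I|=N-\ell$.*

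**(a)** *Some partition $\mu\subseteq\lambda$ occurs in $H^q(\mathbf e_I;b-\epsilon_s)$ for some $I$ with $|I|=N-\ell+1$.*

**(b)** *If $V$ has basis $v_0,\dots,v_{\ell-1}$, then the $\lambda$-isotypic part of $H^q(\mathbf e;b)$ lies in the span of the products $\Delta z$. Here $z\in H^q(\mathbf e_I;b-\epsilon_s)$, the complement of $I$ is $\{i_1,\dots,i_{\ell-1}\}$, and*
$$\Delta=\sum_\sigma\operatorname{sgn}(\sigma)\,v_{\sigma(0)}\otimes v_{\sigma(1)}g_1\otimes\cdots\otimes v_{\sigma(\ell-1)}g_{\ell-1},\qquad g_j\in R_{e_{i_j}-\epsilon_s}.$$

*Proof.* Evaluate the complex on the super vector space $V\oplus\mathbb C\xi$, with $\xi$ odd, and take the part of degree $\ell$ in $\xi$. Polynomial functors are semisimple, so this operation commutes with cohomology. It turns $S_\lambda$ into $S_{\bar\lambda}V$, where $\bar\lambda$ is $\lambda$ with its first column removed.

Since $\xi^2=0$, each tensor factor of a term of the complex contains $\xi$ at most once. The tensors whose first factor contains $\xi$ form the subcomplex
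$$\bigoplus_{|I|=N-\ell+1}\xi\, C(\mathbf e_I;b-\epsilon_s)\otimes\bigotimes_{i\notin I}\xi R_{e_i-\epsilon_s}.$$
The quotient is
$$\bigoplus_{|I|=N-\ell}C(\mathbf e_I;b)\otimes\bigotimes_{i\notin I}\xi R_{e_i-\epsilon_s},$$
and it has no cohomology in position $q$. So the cohomology in position $q$ comes from the subcomplex. Pieri's rule gives (a).

For (b), let $\Theta$ be the product of the $\ell$ anticommuting odd operators $v_j\,\partial/\partial\xi$. It maps the part of $(\bigwedge^\ell\otimes S_{\bar\lambda})(V\oplus\mathbb C\xi)$ of degree $\ell$ in $\xi$ onto $\bigwedge^\ell V\otimes S_{\bar\lambda}V$. The same surjectivity therefore holds for the summand $S_\lambda$. Finally, $\Theta$ sends $\xi z\otimes\xi g_1\otimes\cdots\otimes\xi g_{\ell-1}$ to $\pm\Delta z$. $\square$

## 2. The partitions in $H^1$ have a long first row.

In this section $t=1$ and $V=V_1$. We prove the following estimate.

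**Proposition 2.1.** *Let $d\ge3$, and let $\mathbf e$ be a tuple of length $a$ whose entries are at least $d-1$. Suppose that $\mu$ occurs in $H^1(\mathbf e;b)$.*

**(a)** *If $b\ge d-1$ and $a\le2d-1$, then $\mu_1+a\ge4d-3$.*

**(b)** *If $d\ge4$, $b\ge d$, $a\le3d-2$, $\ell(\mu)\le d-2$, and $|\mu|\ge a(d-1)+d+3$, then $\mu_1+a\ge6d-6$.*

If $b\ge0$ and $H^1(\mathbf e;b)\neq0$, then $a\ge b+2$ by 1.3(c). We begin with the case $a=b+3$.

**Lemma 2.2.** *Let $b\ge2$, and let $\mathbf e$ be a tuple of $a=b+3$ positive integers. If $\mu$ occurs in $H^1(\mathbf e;b)$ and $\ell(\mu)\le3$, then $\mu_3\le\max e_i$.*

*Proof.* We may assume that $\ell(\mu)=\dim V=3$. Write
$$\mathcal R=\operatorname{Sym}\big({\textstyle\bigwedge^2}V\oplus V^{\oplus a}\big)=\mathbb C[u,y_1,\dots,y_a],$$
where each letter stands for three variables. Let $\mathcal B$ be the tensor product of $\bigwedge^3V$ with the component of $\mathcal R$ of degree $b$ in $u$ and degree $e_k-1$ in each $y_k$. Bott's theorem gives
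$$H^1(M_1^{\otimes(b+1)}(b-1))=H^1((\operatorname{Sym}_{b+1}M_1)(b-1))=\operatorname{Sym}_b({\textstyle\bigwedge^2}V).$$
Also, $\bigwedge^2M_1=\bigwedge^3V\otimes\mathcal O(-1)$.

For $i\ne j$, consider the map $\bigwedge^2M_1\otimes\operatorname{Sym}_{b+1}M_1\to M_1^{\otimes a}$ which places the alternating tensor in positions $i$ and $j$. Together with the multiplication maps $M_1\otimes R_{e_k-1}\to M_{e_k}$, it induces
$$\zeta_{ij}\colon\mathcal B\to H^1(\mathbf e;b).$$
We have $\zeta_{ji}=-\zeta_{ij}$. Since $\bigwedge^3M_1=0$, we also have
$$\zeta_{ij}+\zeta_{jk}+\zeta_{ki}=0.\tag{2.3}$$

Let $I$ be the complement of $\{i,j\}$. The map $\zeta_{ij}$ is obtained from
$$\operatorname{Sym}_b({\textstyle\bigwedge^2}V)\otimes\bigotimes_{k\in I}R_{e_k-1}\to H^1(\mathbf e_I;b-1)\tag{2.4}$$
by multiplying with the cycles $\Delta$. The map $M_1\otimes R_{e-1}\to M_e$ is surjective, with $1$-regular kernel $\bigwedge^2M_1\otimes R_{e-2}$. Hence the tensor product of $b+1$ such maps has a $(b+1)$-regular kernel, and (2.4) is surjective. By 1.3(c) and 1.5(b), $\mu$ occurs in the image of some $\zeta_{ij}$.

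Let $q_k=u\wedge y_k$ and $D_{klm}=y_k\wedge y_l\wedge y_m$. Each of these elements spans a copy of $\bigwedge^3V$ in $\mathcal R$. Let $\mathfrak p$ be the ideal which they generate. Let $\mathfrak p_i$ and $\mathfrak p_{ij}$ be the ideals generated by those which do not involve the indicated subscripts.

By 1.5(a) and 1.3(c), every partition in the target of (2.4) has at most two rows. Therefore $\zeta_{ij}$ kills $\mathfrak p_{ij}$. It follows from (2.3) that $\zeta_{ij}$ and $\zeta_{ik}$ agree on multiples of $q_i$. So $\zeta_{ij}$ kills $q_i\mathfrak p_{ik}$ for every $k\neq i$. Since $a\ge5$, the sum of these ideals is $q_i\mathfrak p_i$. Similarly, $\zeta_{ij}$ kills $q_j\mathfrak p_j$.

Cramer's rule shows that $(q_1,\dots,q_a)$ agrees with $\mathfrak p$ in positive degree in $u$. Thus $\mu$ occurs in the tensor product of $\bigwedge^3V$ with the appropriate component of one of
$$\mathcal R/\mathfrak p,\qquad q_i\cdot\mathcal R/\mathfrak p_i,\qquad q_j\cdot\mathcal R/\mathfrak p_j.$$

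By the first fundamental theorem for $SL_3$, the algebra of highest weight vectors of $\mathcal R$ is generated by the $q_k$, the $D_{klm}$, and elements of weights $(1,0,0)$ and $(1,1,0)$. So the partitions in $\mathcal R/\mathfrak p$ have at most two rows, and the first case gives $\mu_3=1$.

The ring $\mathcal R/\mathfrak p_i$ is the tensor product of $\mathbb C[y_i]$ with a ring of the same kind as $\mathcal R/\mathfrak p$. The relevant degree in $y_i$ is $e_i-2$. Pieri's rule gives $\mu_3\le2+(e_i-2)=e_i$ in the second case. The third case is the same. $\square$

**Lemma 2.5.** *Retain $d$, $\mathbf e$, $a$, $b$, and $\mu$ from Proposition 2.1. Put $m=d-1$, fix an integer $\Lambda\ge\mu_1$, and define*
$$\delta(j)=(j+2)m+j-2\Lambda.$$
*Let $b_0\le b$ satisfy $\delta(0)\le0<\delta(b_0)$, and put $\tau=\lceil\delta(b_0)/d\rceil$. Then there are integers $1\le x_1\le\cdots\le x_\tau\le a-b_0-2$ with*
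$$(x_i-x_{i-1})(\Lambda-m)>(i-1+x_{i-1})\,m\quad\text{for }2\le i\le\tau.\tag{2.6}$$
*If $\delta(1)\le0$, then one may take $x_1\ge2$.*

*Proof.* For $j\ge0$, consider all $V$ and all tuples $\mathbf e'$ with entries at least $m$ such that $H^1(\mathbf e';j)$ contains a partition $\lambda$ with $\lambda_1\le\Lambda$. Let $j+2+x(j)$ be the least length of such a tuple. Then $x(j)\ge0$ and $x(b)\le a-b-2$.

Suppose that $j\ge1$ and $x(j)$ is finite. Take a shortest $\mathbf e'$ and a corresponding $\lambda$, with $\ell$ rows. We have $\ell\ge2$, because a point has no first cohomology. Lemma 1.5(a) gives
$$x(j)-x(j-1)\ge\ell-2\ge0.$$
Furthermore,
$$\ell\Lambda\ge|\lambda|=j+\sum e'_i\ge2\Lambda+\delta(j)+x(j)m.$$
Hence
$$(x(j)-x(j-1))\Lambda\ge\delta(j)+x(j)m.\tag{2.7}$$
In particular, $x(j)\ge1$ when $\delta(j)>0$.

If $j\ge2$ and $x(j)=1$, then $\ell\le3$, and Lemma 2.2 gives $2\Lambda\ge|\lambda|-\max e_i'\ge(j+2)m+j$. So $x(j)\ge2$ when $j\ge2$ and $\delta(j)>0$.

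Take $x_i=x(b_0-\tau+i)$. The function $\delta$ has slope $d$, so $\delta(b_0-\tau+i)>(i-1)m$. Now (2.6) follows from (2.7). $\square$

*Proof of Proposition 2.1.* **(a)** Suppose that $\mu_1\le\Lambda=4m-a$. Take $b_0=m$ and put $y=a-m-2$. Then $0\le y\le m-1$, and
$$\Lambda=3m-2-y,\qquad\delta(0)\le0,\qquad\delta(m)=m^2-3m+4+2y>0.$$
Since $\Lambda-m<2m$, (2.6) gives $x_i-x_{i-1}>(i-1+x_{i-1})/2$. By induction, $x_i\ge\binom{i+1}2$. Thus
$$\tau(m+1)\ge\delta(m)\ge m^2-3m+4+\tau(\tau+1).$$
This says that $(\tau-\frac m2)^2+\frac34(m-2)^2+1\le0$, which is impossible.

**(b)** Suppose that $\mu_1\le\Lambda=6d-7-a$. Take $b_0=d$ and put $y=a-d-2$. Then $0\le y\le2d-4$, and
$$\Lambda=5d-9-y,\qquad\delta(1)<0,\qquad\delta(d)=(d-4)^2+2y.$$
The hypotheses on $\mu$ give $(d+1)^2+ym\le|\mu|\le(d-2)\Lambda$. This is impossible for $d=4$. It forces $y\le1$ for $d=5$, and $y\le3$ for $d=6$.

For $d\ge5$, Lemma 2.5 applies, and $y\ge x_1\ge2$. So $d\ge6$. We have $\Lambda-m=4m-4-y<4m$, and therefore $x_i-x_{i-1}>(i-1+x_{i-1})/4$. Induction, using $(i-4)(i-5)\ge0$, gives $x_i\ge\binom i2+2$. Hence
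$$\tau d\ge(d-4)^2+\tau^2-\tau+4.$$
The discriminant with respect to $\tau$ must be non-negative, and this forces $d\le8$.

For $6\le d\le8$, we have $\delta(d)\ge(d-4)^2+4>d$. Thus $\tau\ge2$, $y\ge3$, and $\Lambda-m\le4m-7\le3m$. Now $x_i-x_{i-1}>(i-1+x_{i-1})/3$. Induction, using $(i-2)(i-3)\ge0$, gives $x_i\ge\binom{i+1}2+1$. In particular $y\ge4$, which excludes $d=6$. Also,
$$\tau d\ge(d-4)^2+\tau^2+\tau+2,$$
and this has no real solution $\tau$ when $d$ is $7$ or $8$. $\square$

## 3. A variable hyperplane.

Return to arbitrary $t$. Put $\epsilon=\epsilon_1$ and $n=n_1\ge1$. Let $\overline H^q(\mathbf e;b)$ be the cohomology obtained when $V_1$ is replaced by a space $\overline V$ of dimension $n$. The tuple $\mathbf e-\epsilon$ is obtained by subtracting $\epsilon$ from every entry of $\mathbf e$.

**Theorem 3.1.** *Let $\mathbf e$ have length $N$, with all $e_i\ge2\epsilon$. Let $b\ge-\epsilon$, and let $c$ be a positive integer. Then $H^2(\mathbf e;b)=0$, provided the following three conditions hold.*

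**(i)** *$\overline H^q(\mathbf e_A;b+v\epsilon)=0$ whenever $q\ge1$, $v\ge1$, and $|A|\le c-v$.*

**(ii)** *$H^q(\mathbf e_J-\epsilon;b+v\epsilon)=0$ for all $J$ and all $q\ge2$, where $v=\max(c-N+|J|,0)$.*

**(iii)** *Let $\{1,\dots,N\}$ be the disjoint union of $A$, $K$, $J'$, and $J''$, and let $0\le u<\min(|K|,|A|+|K|-c)$. Then*
$$\overline H^q(\mathbf e_A,\mathbf e_{J'}-\epsilon;\ b+\Sigma_K-u\epsilon)$$
*is zero for $q\ge2$. For $q=1$, every partition $\mu$ which occurs with respect to $\overline V$ satisfies*
$$\mu_1>w:=|J'|+2|J''|+u.$$

*Proof.* Let $\mathbb P^\vee$ be the space of lines in $V_1$, with canonical bundle $\omega$ and universal quotient $\mathcal V=V_1/\mathcal O(-1)$. Write $\langle j\rangle$ for the twist by $\mathcal O_{\mathbb P^\vee}(j)$. Let $D\subset X\times\mathbb P^\vee$ be the incidence divisor, so that $\mathcal O(D)=\mathcal O(\epsilon)\langle1\rangle$. For a sheaf $\mathcal A$ on $X\times\mathbb P^\vee$, put
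$$h^j(\mathcal A)=H^{n+j}(X\times\mathbb P^\vee,\mathcal A\otimes\omega).$$
Let $E$ be the pullback of $\bigotimes_iM_{e_i}(b)$. Then $h^2(E)=H^2(\mathbf e;b)$. We construct a bundle $G\supseteq E$ with $h^1(G/E)=0$ and $h^2(G)=0$, which proves the theorem.

*Construction of $G$.* For an entry $e$ of $\mathbf e$, multiplication by the universal linear form gives subbundles
$$W'=R_{e-\epsilon}\otimes\mathcal O\langle-1\rangle\subset W=R_e\otimes\mathcal O\qquad\text{and}\qquad M'=M_{e-\epsilon}\langle-1\rangle\subset M_e.$$
Put $\overline W=W/W'$ and $\overline M_e=\ker(\overline W|_D\to\mathcal O_D(e))$. There is an exact sequence
$$0\to W'|_D\to M_e|_D\to\overline M_e\to0.\tag{3.2}$$
For $b'\ge0$, the higher direct images on $\mathbb P^\vee$ of $\bigotimes\overline M_{e'_i}(b')$ are the functors $\overline H^q(\mathbf e';b')$, evaluated on $\mathcal V$.

Let $M^\flat_e$ be the kernel of $M_e\to\overline M_e$, and define
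$$G=E+\Big(\bigotimes_iM^\flat_{e_i}\Big)(b)(cD)\ \subseteq\ E(cD).$$

We describe $G$ near a point of $D$. Let $z$ be a local equation of $D$, and trivialize the line bundles. Choose local sections $g'$ of $W'$ and $g$ of $W$ which evaluate to $z$ and $1$ in $\mathcal O(e)$. Choose a complement $U\subset M_e$ of $W'\oplus\mathcal Og$ in $W$, and put $f=g'-zg$. Then
$$M_e=M'\oplus\mathcal Of\oplus U,\qquad M_e^\flat=M'\oplus\mathcal Of\oplus zU,\qquad\overline W=\mathcal Og\oplus U.$$
Use a set as an exponent to indicate a tensor product over that set. We obtain
$$G=\bigoplus z^{-\max(c-|A|,0)}\,M'^J\otimes f^K\otimes U^A,\tag{3.3}$$
where the sum is over the decompositions $\{1,\dots,N\}=J\sqcup K\sqcup A$.

*The sheaf $G/E$.* Filter by the order $v\ge1$ of the pole along $D$, and then by (3.2). By (3.3), the factors are
$$\overline M^A\otimes W'^{A^c}(b+v\epsilon)\langle v\rangle,\qquad|A|\le c-v.$$
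They have no higher direct images on $\mathbb P^\vee$, by (i). Since $\dim\mathbb P^\vee=n$, we get $h^1(G/E)=0$.

*The bundle $G$.* The subbundles $M'$ induce a filtration of $G$. Its factors are indexed by the sets $J$ and have the form $Q_I\otimes M'^J(b)$, where $I=J^c$ and $Q_I$ agrees with $\overline W^I$ away from $D$. The image of $f$ in $\overline W$ is $-zg$. So (3.3) gives, locally,
$$Q_I=\bigoplus_{I=K\sqcup A}z^{\min(|K|,\,|I|-c)}\,g^K\otimes U^A.\tag{3.4}$$

If $|I|\le c$, then $Q_I=\overline W^I((c-|I|)D)$. The bundles $\overline W$ come from $\mathbb P^\vee$, so the factor has $h^2=0$ by (ii) and the Künneth formula.

If $|I|>c$, then $Q_I\subseteq\overline W^I$, and $h^2(\overline W^I\otimes M'^J(b))=0$ for the same reason. It remains to prove that $h^1$ vanishes on $(\overline W^I/Q_I)\otimes M'^J(b)$.

Filter $\overline W^I/Q_I$ by the powers of the ideal of $D$, and then by the inclusions $\overline M_e\subset\overline W|_D$. By (3.4), the factors are $\overline M^A(\Sigma_K-u\epsilon)\langle-u\rangle$, with $0\le u<\min(|K|,|I|-c)$. Next apply (3.2) to $e-\epsilon$. It shows that $M'|_D$ is an extension of $\overline M_{e-\epsilon}\langle-1\rangle$ by a sum of copies of $\mathcal O_D\langle-2\rangle$. We are left with the bundles
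$$\bigotimes_{i\in A}\overline M_{e_i}\otimes\bigotimes_{i\in J'}\overline M_{e_i-\epsilon}\,(b+\Sigma_K-u\epsilon)\langle-w\rangle$$
on $D$, in the notation of (iii).

By (iii) and the Leray spectral sequence, $h^1$ of such a bundle is a sum of groups
$$H^n(\mathbb P^\vee,S_\mu\mathcal V\langle-w\rangle\otimes\omega)=H^0(\mathbb P^\vee,S_\mu\mathcal V^*\langle w\rangle)^*$$
with $\mu_1>w$. These groups vanish by Bott's theorem. $\square$

## 4. One factor.

Put $g(1)=6$, $g(2)=8$, and $g(d)=3d$ for $d\ge3$.

**Theorem 4.1.** *Let $t=1$ and $d\ge1$, and let $\mathbf e$ be a tuple of length $N$ whose entries are at least $d$.*

**(a)** *If $N\le2d$, then $H^2(\mathbf e;-1)=0$.*

**(b)** *If $N<3d$ and $b\ge0$, then $H^2(\mathbf e;b)=0$.*

**(c)** *If every entry equals $d$, $N<g(d)$, and $b\ge0$, then $H^2(\mathbf e;b)=0$.*

*Proof.* Let $\nu(d,b)$ be the least length of a tuple $\mathbf e$, with entries at least $d$, such that $H^2(\mathbf e;b)\ne0$ for some $V$. If $b\ge-1$, then every partition in $H^2(\mathbf e;b)$ has at least three rows, by 1.3(a) on $\mathbb P^1$. If $\lambda$ occurs for a shortest tuple, then Lemma 1.5 gives
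$$\nu(d,b)\ge\nu(d,b-1)+\ell(\lambda)-1\ge\nu(d,b-1)+2\qquad(b\ge-1).\tag{4.2}$$
By 1.3(b), it follows that $H^q(\mathbf e;b)=0$ for all $q\ge2$ when $b\ge-1$ and $N<\nu(d,b)$.

Observation 1.3(b),(c) gives $\nu(d,-2)\ge d+1$. So (4.2) proves (a) for $d\le2$. Once (a) is known, (4.2) proves (b) for $d\le3$, and it reduces (b) to the case $b=0$. We prove the remaining cases by induction on $d$, first for (a) and then for (b).

In case (a), put $b=-1$, $c=2$, and $\Phi(d)=2d+1$. In case (b), put $b=0$, $c=3$, and $\Phi(d)=3d$. In both cases $\Phi(d)=\Phi(d-1)+c$. Suppose that $N=\nu(d,b)<\Phi(d)$ and that $\lambda$ occurs in $H^2(\mathbf e;b)$. In case (b), (4.2) and (a) give $3d-1\ge2d+\ell(\lambda)$, so we may take $\dim V=d-1$. We obtain a contradiction by checking the conditions of Theorem 3.1.

Condition (i) follows from 1.3(c). Condition (ii) holds because
$$|J|\le N-c+v<\Phi(d-1)+v\le\nu(d-1,b+v).$$

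In (iii), put $a=|A|+|J'|$ and $b'=b+\Sigma_K-u$. Then $a\le N-1$ and $b'\ge b+d$. The groups with $q\ge2$ vanish, because $a<\Phi(d-1)+2\le\nu(d-1,b')$. Let $\mu$ occur for $q=1$. Since $|A|+|K|-u\ge c+1$ and $|K|\ge1$, we have
$$w+a=2N-|A|-2|K|+u\le2N-c-2$$
and
$$|\mu|\ge a(d-1)+|A|+b+|K|d-u\ge a(d-1)+b+c+d.$$
In case (a) this gives $w+a\le4d-4$. In case (b) it gives $w+a\le6d-7$, and $\ell(\mu)\le\dim\overline V=d-2$. In both cases Proposition 2.1 gives $\mu_1>w$. This proves (a) and (b).

For (c), only $d\le2$ remains. From (4.2) we have $\nu(1,0)\ge6$, $\nu(2,0)\ge7$, and $\nu(2,1)\ge9$. If $H^2(M_2^{\otimes7})\neq0$, then (4.2) shows that its partitions have three rows. So we may work on $\mathbb P^2$. There $M_2$ is semistable of slope $-2/5$ by [F, Corollary 2.2]. Hence $M_2^{\otimes7}$ is semistable of slope greater than $-3$, and its second cohomology vanishes by Serre duality. $\square$

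## 5. Several factors.

Let $L=\mathcal O(d_1,\dots,d_t)$, with all $n_s$ and $d_s$ positive. Call $(X,L)$ *$N$-acyclic* if $H^2(M_L^{\otimes k}(b))=0$ for all $k\le N$ and all $b\ge0$. By 1.3(b), the same vanishing then holds for every $H^q$ with $q\ge2$.

Let $\theta(X,L)$ be the smallest of the numbers
$$g(d_s)\ \text{ for } n_s\ge2,\qquad\text{and}\qquad2\max(d_r,2)+2d_s\ \text{ for } r\ne s\text{ with }d_r\le d_s.$$
It is $\infty$ if $X=\mathbb P^1$. It does not decrease when a factor is deleted or is replaced by a line. In this section we prove Theorem 5.1.

**Theorem 5.1.** *If $N<\theta(X,L)$, then $(X,L)$ is $N$-acyclic.*

**Lemma 5.2.** *Let $d\ge2$ and $N<3d$. If every $e_i\ge d\mathbf 1$ and $b\ge0$, then $H^2(\mathbf e;b)=0$.*

*Proof.* Suppose first that every $e_i=d\mathbf1$. Let $S=\operatorname{Sym}R_{\mathbf1}$, and let $T$ be the $S$-module $\bigoplus_{j\ge0}R_{b+j\mathbf1}$. The space $\operatorname{Tor}_i^S(T,\mathbb C)_{i+q}$ is a summand of $H^q(\mathbf1,\dots,\mathbf1;b)$, where the tuple has length $i+q$. It vanishes for $q>i$, by 1.3(b),(c). So the $i$-th term of the minimal resolution of $T$ is a sum of modules $S(-j)$ with $j\le2i$.

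Form the complex of Definition 1.2 over $S$ for the tuple $(d,\dots,d)$, tensor it with $T$, and take degree zero. The result has $C(\mathbf e;b)$ as a summand, because $S_d\to R_{d\mathbf1}$ is surjective. Its second cohomology is built from subquotients of the groups $H^{2+i}(d,\dots,d;-j)$ over $S$, with $j\le2i\le di$. These vanish by 1.3(b) and 4.1(b).

In general, we use induction on the sum of all coordinates of all $e_i$. Suppose that $e'=e_N-\epsilon_s\ge d\mathbf1$. The kernel of $V_s\otimes R_{e'}\otimes\mathcal O\to\mathcal O(e_N)$ is the sum of $M_{e_N}$ and a trivial bundle. It is also an extension of $M_{\epsilon_s}(e')$ by $V_s\otimes M_{e'}$. The induction hypothesis takes care of $M_{e'}$.

The bundle $M_{\epsilon_s}$ has a Koszul resolution whose $i$-th term is a sum of copies of $\mathcal O(-(i+1)\epsilon_s)$, for $0\le i<n_s$. So it suffices to show that
$$H^{2+i}(e_1,\dots,e_{N-1};\,b+e'-(i+1)\epsilon_s)=0.$$
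After $i$ applications of 1.3(b) the twist is non-negative, and the induction hypothesis applies. $\square$

Write $X=\mathbb P(V_1)\times Y$ and $L=\mathcal O(d)\boxtimes L_Y$. Let $M_Y$ be the syzygy bundle of $L_Y$, and let $f$ be the smallest degree of $L_Y$. By (1.4), $M_L^{\otimes k}(b)$ has a filtration whose factors are sums of copies of
$$M_d^{\otimes j}(b_1)\boxtimes\big(M_Y^{\otimes(k-j)}\otimes L_Y^j(b_Y)\big),\qquad0\le j\le k.\tag{5.3}$$
The factor with $j=0$ is a subbundle. Suppose that $b_1\ge-1$ and $b_Y\ge0$. By the regularity of $M_d^{\otimes j}$ and 1.3(c), the Künneth component $H^1\otimes H^1$ of (5.3) vanishes unless
$$j\ge b_1+2\qquad\text{and}\qquad k-j\ge jf+2.\tag{5.4}$$

**Lemma 5.5.** *Let $n_1=1$, and let $(Y,L_Y)$ be $N$-acyclic. For $\kappa\in\{1,2\}$, let $P_\kappa(d)$ be the assertion that $H^2(M_L^{\otimes k}(b))=0$ whenever*
$$b_1\ge\kappa-2,\qquad b_Y\ge0,\qquad k\le\min(N,\,2d+\kappa(f-1)+1).$$
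*Then $P_1(d)$ holds for all $d\ge1$, and $P_2(2)$ holds. Furthermore, $P_2(d-1)$ implies $P_2(d)$ if $d\ge4$, or if $d=3$ and $f\le4$.*

*Proof.* The assertion $P_\kappa(\kappa)$ follows from (5.3) and (5.4). We show that $P_\kappa(d-1)$ implies $P_\kappa(d)$ whenever $d>\kappa$ and
$$(f-1)(d-2\kappa)+\kappa+2>0.\tag{5.6}$$
This covers all of the stated cases.

If $b\ge0$ and $k\le N$, then every partition in $H^2(M_L^{\otimes k}(b))$ has two rows with respect to $V_1$, because $Y$ is $N$-acyclic. Apply Lemma 1.5 to the least $k$ for which this group is non-zero. It shows that raising $b_1$ by one extends the range of vanishing in $k$ by at least one, up to $N$. In particular, we may assume that $b_1=\kappa-2$.

Apply Theorem 3.1, with $c=2$, to the tuple of length $k$. Condition (i) follows from 1.3(c) on $Y$. Condition (ii) follows from $P_\kappa(d-1)$ and the preceding paragraph. In (iii), the groups with $q\ge2$ vanish because $Y$ is $N$-acyclic.

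If the group with $q=1$ is non-zero, then $a=|A|+|J'|\ge f+2$, by 1.3(c) on $Y$. The space $\overline V$ has dimension one, so
$$\mu_1=|\mu|=(a+|K|)d-|J'|+b_1-u.$$
Also, $|J'|+|J''|+u\le k-3$. Therefore
$$\mu_1-w\ge(f+3)d+\kappa-2-2(k-3),$$
and this is at least the left side of (5.6). $\square$

*Proof of Theorem 5.1.* We use induction on $t$. The case $t=1$ is Theorem 4.1(c), or is trivial if $X=\mathbb P^1$. Let $t\ge2$, and order the factors so that $d_1$ is the smallest degree. Then $\mathbb P(V_1)$ and $Y$ are $N$-acyclic.

If $d_1\le2$, then $N<2f+4$, and (5.3) and (5.4) finish the proof. If $d_1\ge3$ and $n_1\ge2$, then $N<3d_1$, and Lemma 5.2 applies.

There remains the case $n_1=1$ and $d_1\ge3$. The desired statement is $P_2(d_1)$. By Lemma 5.5, we may assume that $d_1=3$ and $N\le2f+5$.

Replace every factor, for the moment, by a line. For each $s\ge2$, apply Lemma 5.5 with the $s$-th factor in the first position. The product of the other factors is $N$-acyclic and has smallest degree $3$. So $P_1(d_s)$ and $P_2(d_s)$ hold. Returning to $X$, we obtain the following statement.

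> **(5.7)** Suppose that $k\le N$ and $b\ge0$, or that $k\le N-2$ and $b\ge-\epsilon_s$ for some $s\ge2$. Then each irreducible summand of $H^2(M_L^{\otimes k}(b))$ has at least three rows with respect to some $V_r$.

Suppose that $H^2(E)\ne0$ for $E=M_L^{\otimes k}(b)$, where $b\ge0$ and $k\le N$ is minimal. By (5.7), a partition with $\ell\ge3$ rows occurs with respect to some $V_s$, with $s\ge2$. We may take $\dim V_s=\ell$. By Lemma 1.5(b), some product $\Delta z$ is non-zero, where
$$z\in H^2(E'),\qquad E'=M_L^{\otimes k'}(b-\epsilon_s),\qquad k'\le N-2\le2f+3.$$

Let $E_0\subseteq E$ and $E_0'\subseteq E'$ be the subbundles given by $j=0$ in (5.3). Since $Y$ is $N$-acyclic, only the components $H^1\otimes H^1$ with $j\ge2$ contribute to $H^2(E'/E'_0)$. In such a component, the group on $Y$ has at most $2f+1$ tensor factors, and every coordinate of its twist is at least $2f-1$.

If that group contained a partition with three or more rows, then Lemma 1.5(a) would give a non-zero $H^1$ with at most $2f-1$ factors and all coordinates of the twist at least $2f-2$. This contradicts 1.3(c). So every summand of $H^2(E'/E'_0)$ has at most two rows with respect to every $V_r$.

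By (5.7), the map $H^2(E')\to H^2(E'/E_0')$ is zero. Hence $z$ comes from $H^2(E'_0)$. Multiplication by $\Delta$ carries $E_0'$ into $E_0$, since $s\ge2$. Finally, $H^2(E_0)=0$ because $Y$ is $N$-acyclic. Thus $\Delta z=0$, a contradiction. $\square$

## 6. The index.

**Theorem 6.1.** *The index of $(X,L)$ is $\gamma(X,L)-3$.*

*Proof.* The Koszul resolution of $\bigwedge^{p+2}M_L$ gives
$$K_{p,q}(X,L)=H^2\big(X,{\textstyle\bigwedge^{p+2}}M_L\otimes L^{q-2}\big)\qquad\text{for }q\ge2.$$

*Vanishing.* We show that $H^2(\bigwedge^NM_L(b))=0$ for $N<\gamma=\gamma(X,L)$ and $b\ge0$. Order the factors by increasing degree, and order factors of equal degree by decreasing dimension.

If $d_1\ge2$ and $(n_1,d_1)\ne(2,2)$, then $\gamma=\theta(X,L)$. Exterior powers are summands of tensor powers, so Theorem 5.1 applies.

In the remaining cases, write $X=\mathbb P(V_1)\times Y$. A comparison of the two lists shows that $\gamma\le\theta(Y,L_Y)$, where $\theta=\infty$ for a point. So $Y$ is $N$-acyclic. By (1.4), $\bigwedge^NM_L(b)$ has a filtration with factors
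$${\textstyle\bigwedge^j}M_{d_1}(b_1)\boxtimes\Big({\textstyle\bigwedge^{N-j}}(\operatorname{Sym}_{d_1}V_1\otimes M_Y)\otimes L_Y^j(b_Y)\Big).$$
The bundle on $Y$ has no second cohomology.

If $d_1=1$, then $\bigwedge^jM_1(b_1)$ has no higher cohomology, and we are done. If $(n_1,d_1)=(2,2)$, then $j\le5$, and $H^2(\bigwedge^jM_2(b_1))=0$ by 4.1(c). In this case $N<2f+4$ when $Y$ is not a point, so the component $H^1\otimes H^1$ vanishes by (5.4).

*Non-vanishing.* By functoriality, the Koszul groups of a product of linear subspaces of some of the factors are summands of those of $X$. So it suffices to prove that $K_{p,2}\neq0$ in the six cases of the table below.

Let $m=\dim X$, $r=h^0(L)-1$, $B=\omega_X\otimes L^{m-1}$, and $k=r-m-p$. In each case $H^0(B\otimes L^{-1})=0$. So Green's duality theorem [G, I, 2.c.6] gives
$$K_{p,2}(X,L)^*\cong H^0({\textstyle\bigwedge^k}M_L\otimes B).$$

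| $X$ | $L$ | $B$ | $k$ | $p+2$ |
|---|---|---|---|---|
| $\mathbb P^2$ | $d\ge3$ | $d-3$ | $h^0(B)-1$ | $3d$ |
| $\mathbb P^1\times\mathbb P^1$ | $(d,d')\ge(2,2)$ | $(d-2,d'-2)$ | $h^0(B)-1$ | $2d+2d'$ |
| $(\mathbb P^1)^3$ | $(1,1,d)$ | $(0,0,2d-2)$ | $2d-2$ | $2d+4$ |
| $\mathbb P^3$ | $2$ | $0$ | $0$ | $8$ |
| $\mathbb P^1\times\mathbb P^2$ | $(1,2)$ | $(0,1)$ | $2$ | $8$ |
| $\mathbb P^2\times\mathbb P^2$ | $(1,1)$ | $(0,0)$ | $0$ | $6$ |

In the third case, $M_L$ contains $\mathcal O(0,0,-1)^{\oplus4d}$, which gives a non-zero section. In the other cases, $k=h^0(B)-1$, and a section of $L\otimes B^{-1}$ embeds $M_B$ in $M_L$. Then $\bigwedge^kM_B=B^{-1}$ gives a non-zero section. $\square$

**Corollary 6.2.** *Let $A$ be a standard $\mathbb Z^t$-graded commutative $\mathbb C$-algebra which is Koszul for the total grading. If $d\ge2$ and $e\ge d\mathbf1$, then the diagonal subalgebra $\bigoplus_jA_{je}$ satisfies $N_{3d-3}$. In particular, a line bundle on $G/P$ satisfies $N_{3d-3}$ if it has degree at least $d$ on every Schubert curve.*

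*Proof.* We use the transfer argument of [BCR1]. Write $A$ as a quotient of the polynomial ring $R$ on its linear part. The $i$-th term of the minimal resolution of $A$ over $R$ is generated in total degrees at most $2i$; see [ACI].

Let $\mathbf e=(e,\dots,e)$ have length $p+2<3d$, and let $q\ge2$. The Koszul group $K_{p,q}$ of the diagonal subalgebra over $\operatorname{Sym}R_e$ is built from subquotients of groups $H^{2+i}(\mathbf e;b)$ with $b\ge-2i\mathbf1$. These vanish by 1.3(b) and Lemma 5.2. The Koszul group over $\operatorname{Sym}A_e$ is a summand of the one over $\operatorname{Sym}R_e$.

The last assertion follows because the multi-homogeneous coordinate ring of $G/P$ is Koszul [IM, Be]. $\square$

**Example.** Let $n\ge2$ and $d\ge3$. The bundle $\mathcal O(1,d)$ on $\mathbb P^m\times\mathbb P^n$ has index $3d-3$ for every $m$. The general bound of [BCR2] gives $2$ in this case. For $d'\ge2$, the bundle $\mathcal O(d',d)$ on $\mathbb P^1\times\mathbb P^n$ has index $\min(3d,\,2d+2d')-3$. Thus, when $d\ge5$, raising the degree on the line from one to two lowers the index from $3d-3$ to $2d+1$.

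## References.

[ACI] L. Avramov, A. Conca, and S. Iyengar, *Free resolutions over commutative Koszul algebras*, Math. Res. Lett. **17** (2010).

[Be] R. Bezrukavnikov, *Koszul property and Frobenius splitting of Schubert varieties*, arXiv:alg-geom/9502021.

[Bi] C. Birkenhake, *Linear systems on projective spaces*, Manuscripta Math. **88** (1995).

[BCR1] W. Bruns, A. Conca, and T. Römer, *Koszul homology and syzygies of Veronese subalgebras*, Math. Ann. **351** (2011).

[BCR2] W. Bruns, A. Conca, and T. Römer, *Koszul cycles*, in: Combinatorial aspects of commutative algebra and algebraic geometry, Abel Symp. **6**, Springer, 2011.

[F] H. Flenner, *Restrictions of semistable bundles on projective varieties*, Comment. Math. Helv. **59** (1984).

[GP] F. J. Gallego and B. P. Purnaprajna, *Some results on rational surfaces and Fano varieties*, J. Reine Angew. Math. **538** (2001).

[G] M. Green, *Koszul cohomology and the geometry of projective varieties, I and II*, J. Differential Geom. **19** and **20** (1984).

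[HSS] M. Hering, H. Schenck, and G. Smith, *Syzygies, multigraded regularity and toric varieties*, Compos. Math. **142** (2006).

[IM] S. P. Inamdar and V. B. Mehta, *Frobenius splitting of Schubert varieties and linear syzygies*, Amer. J. Math. **116** (1994).

[JPW] T. Józefiak, P. Pragacz, and J. Weyman, *Resolutions of determinantal varieties and tensor complexes associated with symmetric and antisymmetric matrices*, Astérisque **87–88** (1981).

[L] A. Lascoux, *Syzygies des variétés déterminantales*, Adv. Math. **30** (1978).

[OP] G. Ottaviani and R. Paoletti, *Syzygies of Veronese embeddings*, Compositio Math. **125** (2001).

[P] J. Park, *Asymptotic vanishing of syzygies of algebraic varieties*, Comm. Amer. Math. Soc. **2** (2022).

[Ra] C. Raicu, *Representation stability for syzygies of line bundles on Segre–Veronese varieties*, arXiv:1209.1183.

[Ru1] E. Rubei, *Resolutions of Segre embeddings of projective spaces of any dimension*, arXiv:math/0404417.

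[Ru2] E. Rubei, *A result on resolutions of Veronese embeddings*, arXiv:math/0309102.

[V] T. Vu, *Fourth Veronese embeddings of projective spaces*, arXiv:2612.47758.

[W] J. Weyman, *Cohomology of vector bundles and syzygies*, Cambridge Tracts in Math. **149**, Cambridge University Press, 2003.
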